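# Connectivity Labels of Length Linear in the Number of Vertex Failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the vertices of every $n$-vertex undirected graph $G$ can be given labels of $O(f\log^2 n)$ bits with the following property. For every set $F$ of at most $f$ vertices and all $s,t\notin F$, the labels of $F\cup\{s,t\}$ alone determine whether $s$ and $t$ are connected in $G-F$. Labels of $O(f\log(2f)\log^3 n)$ bits can be computed in deterministic polynomial time. The best previous bound was $\tilde O(f^2)$, even for Monte Carlo schemes, and $\Omega(f)$ bits are necessary. This settles the label length up to logarithmic factors. As an application, we obtain a connectivity oracle for predictable vertex failures with nearly optimal space.

## 1. Introduction

A vertex-failure connectivity oracle preprocesses a graph $G=(V,E)$, receives a set $F$ of at most $f$ failed vertices, and answers connectivity queries in $G-F$. Centralized oracles are well understood [DP20, LS22]. So are the update and query times of the variant of Hu, Kosinas and Polak, in which the failures are approximately predicted in advance [HKP23, LW24].

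A *labeling scheme* [CT07] is an oracle with no shared memory. Each vertex receives a bit string. The decoder must answer a query $(s,t,F)$ from the labels of $F\cup\{s,t\}$, without access to $G$. The main measure is the maximum label length.

For edge failures, $O(\log^2 n)$ bits suffice [LPS26]. For vertex failures, Parter, Petruschka and Pettie proved a lower bound of $\Omega(f+\log n)$ bits, also for randomized schemes [PPP24]. The known upper bounds are listed below. Throughout, $\tilde O$ hides powers of $\log n$.

| Source | Label length | Guarantee |
|---|---|---|
| Parter, Petruschka [PP22] | $O(\log^3 n)$ for $f=2$ | deterministic |
| Parter, Petruschka, Pettie [PPP24] | $O(f^3\log^5 n)$ | each query correct w.h.p. |
| Parter, Petruschka, Pettie [PPP24] | $O(f^7\log^{13} n)$ | deterministic |
| Long, Pettie, Saranurak [LPS25] | $O(f^2\log^6 n)$ | each query correct w.h.p. |
| Long, Pettie, Saranurak [LPS25] | $O(f^4\log^{7.5} n)$ | deterministic |
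| Long, October 2026 [Lon26] | $\tilde O(f^2)$ | deterministic |

We close the gap between $f$ and $f^2$.

**Theorem 1.** For $1\le f\le n$, every $n$-vertex graph has connectivity labels for $f$ vertex failures of each of the following kinds.

- **(a)** Labels of $O(f\log^2 n)$ bits that answer all queries correctly.
- **(b)** Labels of $O(f\log(2f)\log^2 n)$ bits, computed in expected polynomial time. With probability at least $1-n^{-3}$, they answer all queries correctly simultaneously.
- **(c)** Labels of $O(f\log(2f)\log^3 n)$ bits, computed in deterministic polynomial time, that answer all queries correctly.

The polynomial bounds on construction time do not depend on $f$. The decoder processes the labels of $F$ in $\tilde O(f^3)$ time (expected time in (a) and (b)). It then answers each pair $s,t$ in $\tilde O(f)$ time.

A scheme that answers all queries correctly needs $\Omega(f\log(n/f))$ bits when $f\le n/4$ (Section 6). So (a) is within a factor $O(\log n)$ of optimal whenever $f\le n^{1-\varepsilon}$ for a constant $\varepsilon>0$. It improves the known bound already for $f=2$. By subdividing every edge, the theorem extends to mixed vertex and edge failures.

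The same method applies to predicted failures.

**Theorem 2.** Let $d\ge1$, and let $\widehat D\subseteq V$ be a predicted failure set with $|\widehat D|\le d$. In deterministic polynomial time one can compute labels of $\tilde O(d)$ bits with the following property. For every $D$ with $\eta=|D\triangle\widehat D|\le 2d$ and all $s,t\notin D$, the labels of $(D\triangle\widehat D)\cup\{s,t\}$ determine whether $s$ and $t$ are connected in $G-D$. With random access to the labels, the update takes $\tilde O(1+\eta^3)$ time and each query takes $\tilde O(1+\eta)$ time.

Stored together, these labels form an oracle of size $\tilde O(dn)$. For $d\le n/2$ this is optimal in terms of $d$ and $n$, up to logarithmic factors. The earlier oracles use space $\tilde O(d|E|)$ [HKP23] and $\tilde O(\min\{d|E|,n^2\})$ [LW24]. Both have faster preprocessing than ours, and [LW24] has a faster update, $\tilde O(\eta^2)$.

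### Approach and credit

We follow the framework of Duan and Pettie [DP20] and its successors. The graph is decomposed into a shallow hierarchy of connected clusters. Failures cut the top layer of each damaged cluster into a few segments. Undamaged clusters act as shortcuts between their neighbors. Storing these shortcuts is expensive: even the sparsified shortcut graph of [LPS25] has arboricity $\tilde O(f^2)$.

We do not store individual shortcuts. In our hierarchy every cluster has only $O(f)$ neighbors. We add up all shortcuts in a linear sketch, and the decoder subtracts those that run through damaged clusters. For each segment, the decoder then either recovers its relevant neighbors or learns that it has many. In the second case the segment must lie in one distinguished component.

This requires a hierarchy that has small boundaries, unbreakable layers, and few segments per failure, all at once. The first two properties are those of unbreakable tree decompositions [CLPPS19]. Such decompositions are known with logarithmic depth [ALLS26] and have been used for centralized oracles [LLPSW26]. We obtain all three properties from one local search, which shrinks a hitting set while growing a packing.

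The exchange argument is related to those for brambles [Ree97] and expander hierarchies [LPS25]. We also use the local search of Fürer and Raghavachari [FR94], region growing [GVY96], and dyadic search in sketches [CM05]. We prove the versions we need. As black boxes we use only standard algebraic algorithms and the fact that linear programming and submodular minimization take deterministic polynomial time [GLS81].

**Notation.** Assume $n\ge2$. For $A\subseteq V$, let $N(A)$ be the set of vertices outside $A$ with a neighbor in $A$, and let $N[A]=A\cup N(A)$. The components of a vertex set are the components of the subgraph it induces. We write $\mathbf 1_A$ for the indicator vector of $A$, and $x(A)=\sum_{v\in A}x_v$. A *fault set* is a set of at most $f$ vertices.

## 2. The hierarchy

A *hierarchy* is a rooted forest whose nodes are connected vertex sets, called *clusters*. The roots are the components of $G$. Each cluster $C$ has a nonempty *core* $U_C\subseteq C$, and its children are the components of $C\setminus U_C$.

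The cores partition $V$, so there are at most $n$ clusters. The clusters containing a given vertex form a path starting at a root. If $K$ is a child of $C$, then $N(K)\subseteq U_C\cup N(C)$. Hence $N(K)$ lies in the cores of the proper ancestors of $K$.

**Theorem 3.** For every $G$ and $f\ge1$ there is a hierarchy of depth $O(\log n)$ in which every cluster $C$ satisfies the following, with $q=f$.

- **(H1)** $|N(C)|\le 48f$.
- **(H2)** For every fault set $F$, at most one component of $G-F$ contains more than $q$ vertices of $U_C$.
- **(H3)** There are an ordering $u_1,\dots,u_m$ of $U_C$ and sets $P_1,\dots,P_{m-1}\subseteq C$, called *guards*, such that:
  - $u_i,u_{i+1}\in P_i$;
  - every vertex lies in at most 16 of the guards;
  - if a fault set $F$ is disjoint from $P_i$, then $u_i$ and $u_{i+1}$ are connected in $G-F$.

With $q=O(f\log(2f))$, the hierarchy, orderings and guards can be computed in deterministic polynomial time.

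A guard need not be connected, and the surviving path from $u_i$ to $u_{i+1}$ may leave $C$. We prove Theorem 3 in Section 5. First we use it to construct the labels.

## 3. A sketch that detects density

Identify $V$ with $\{0,\dots,n-1\}$ and fix $k\ge f$. Call $y\in\mathbb Z^V$ *admissible* if its entries are nonnegative and sum to at most $2n^3$.

A *sketch* is an additive map $\mathrm{sk}$ from $\mathbb Z^V$ to a finite abelian group, together with a recovery procedure. It is *correct on $y$* if the procedure, given $\mathrm{sk}(y)$, returns $y$ when $y$ has at most $k$ nonzero entries, and returns "dense" otherwise.

**Lemma 4.**

1. There is an explicit sketch of $O(k\log^2 n)$ bits that is correct on every admissible vector. Recovery takes deterministic $\tilde O(k^2)$ time.
2. There is a random sketch of $O(k\log n)$ bits, specified by $O(f\log n)$ bits, that is correct on each fixed admissible vector with probability at least $1-n^{-2f-4}$. Recovery takes expected $\tilde O(k^2)$ time.

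*Proof.* Fix a prime $p$ with $2n^3<p\le4n^3$. The *moments* of a vector $z$ are the $2k$ numbers
$$\sum_a z_a(a+1)^i \bmod p,\qquad 0\le i<2k.$$
If $z$ is supported on a known set of at most $2k$ indices smaller than $2n$, its moments determine $z$ modulo $p$. Indeed, they give a Vandermonde system, which can be solved with $O(k^2)$ field operations.

(1) Let $\ell=\lceil\log_2 n\rceil$. For $0\le j\le\ell$ define
$$y^{(j)}_a=\sum_{w:\ \lfloor w/2^j\rfloor=a}y_w .$$
The sketch consists of the moments of all the vectors $y^{(j)}$. We recover these vectors for $j=\ell,\ell-1,\dots,0$. The first is supported on $\{0\}$.

Suppose $y^{(j)}$ is known. If it has more than $k$ nonzero entries, then so does $y$, and we return "dense". Otherwise, if $j=0$, we return it. If $j>0$, nonnegativity implies that $y^{(j-1)}$ is supported on the at most $2k$ indices $2a,2a+1$ with $y^{(j)}_a\neq0$. Its entries lie in $[0,p)$, so its moments determine it exactly.

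(2) Choose a prime $p'>n^{2f+5}$ with $O(f\log n)$ bits, and a uniformly random $\xi\in\mathbb F_{p'}$. The sketch consists of the moments of $y$ and the fingerprint $\sum_w y_w\xi^w\bmod p'$.

At most one vector $z\in\{0,\dots,p-1\}^V$ with at most $k$ nonzero entries has the given moments. Reed–Solomon syndrome decoding finds it, or reports that none exists, in expected $\tilde O(k^2)$ time. Randomness in this step affects only the running time. Return $z$ if it exists and has the given fingerprint. Otherwise return "dense".

If $y$ has at most $k$ nonzero entries, then $z=y$. Otherwise any candidate $z$ differs from $y$ modulo $p'$ and does not depend on $\xi$. It is accepted only if $\xi$ is a root of a fixed nonzero polynomial of degree less than $n$. This has probability at most $n/p'$. ∎

## 4. The labeling scheme

Fix a hierarchy from Theorem 3 and a sketch with $k=q+f$. Number the vertices so that every core is an interval, listed in the order of (H3). We name each cluster by the interval of its core.

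### 4.1 The labels

For each vertex $u$ define the vector
$$M_u=\mathbf 1_{N(\{u\})}+\sum_{K:\ u\in N(K)}\mathbf 1_{N(K)},$$
where $K$ ranges over all clusters.

For a cluster $C$, the *$C$-summary* of a vector $y\in\mathbb Z^V$ has two parts:

- the entries of $y$ on $N(C)$, written explicitly;
- the sketch of $y|_{U_C}$, the vector obtained by zeroing the entries outside $U_C$.

Summaries are additive. If the core of $C$ is $u_1,\dots,u_m$, let $\Sigma_C(i)$ be the $C$-summary of $M_{u_1}+\dots+M_{u_i}$. In particular $\Sigma_C(0)=0$.

The label of $v$ contains $n$, $f$, the number of $v$, and the specification of the sketch. For every cluster $C\ni v$, listed from the root down, it also contains:

1. the name of $C$ and the list $N(C)$;
2. the summary $\Sigma_C(|U_C|)$;
3. the pair $(i,\Sigma_C(i))$ for every guard $P_i$ of $C$ that contains $v$.

A vertex lies in $O(\log n)$ clusters and stores at most 17 summaries for each. If a sketch has $\beta$ bits, then by (H1) the label length is
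$$O\big((\beta+f\log n)\log n\big).\tag{1}$$

### 4.2 Processing the failures

Let $F$ be a fault set. Call a cluster *affected* if it meets $F$. Let $Q\supseteq F$ be the union of the cores of the affected clusters. From the labels of $F$, the decoder knows every affected cluster $K$ by name, together with $N(K)$.

Call an unaffected cluster *maximal* if it is a root or its parent is affected. The maximal unaffected clusters partition $V\setminus Q$. Each is connected and has all its neighbors in $Q$. They are therefore exactly the components of $G-Q$.

**Segments.** For each affected cluster $C$, cut the ordering of $U_C$ between $u_i$ and $u_{i+1}$ whenever $P_i$ meets $F$. Every failed vertex of $U_C$ becomes an interval by itself, and we discard these intervals. The remaining intervals are the *segments* of $C$.

By (H3), each segment lies in one component of $G-F$. The segments of all affected clusters partition $Q\setminus F$, and there are $O(f\log n)$ of them. Since guards of $C$ lie inside $C$, the labels of $F$ reveal every cut position and the summary at that position.

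**Links.** Say that $u$ and $w$ are *linked* if they are adjacent, or if both belong to $N(K)$ for some unaffected cluster $K$. This relation is symmetric. Linked vertices outside $F$ are connected in $G-F$.

For a segment $I$ of $C$, define
$$y_I=\sum_{u\in I}M_u-\sum_{K\text{ affected}}|N(K)\cap I|\cdot\mathbf 1_{N(K)}.\tag{2}$$
The second sum cancels exactly the contribution of the affected clusters to the first. Hence $y_I$ is nonnegative, and $y_I(w)>0$ if and only if $w$ is linked to a vertex of $I$. Each entry is at most $n(n+1)$, so $y_I$ is admissible.

The decoder can compute the $C$-summary of $y_I$. The summary of the first sum in (2) is a difference of two known values of $\Sigma_C$, and the second sum is known explicitly. The decoder then runs recovery on the sketch of $y_I|_{U_C}$. Call $I$ *dense* if the answer is "dense". For now, assume that the sketch is correct on all these vectors.

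The decoder builds a graph $\Gamma$ on the segments. For every affected $C$ and every segment $I$ of $C$, it applies three rules.

- **(R1)** For every $w\in N(C)\setminus F$ with $y_I(w)>0$, join $I$ to the segment containing $w$.
- **(R2)** If $I$ is not dense, do the same for every $w\in U_C\setminus F$ with $y_I(w)>0$.
- **(R3)** If $I$ is dense, join it to all other dense segments of $C$.

Rule (R1) is well defined because all ancestors of $C$ are affected, so $N(C)\subseteq Q$.

**Lemma 5.** Two segments are connected in $\Gamma$ if and only if they lie in the same component of $G-F$.

*Proof.* Rules (R1) and (R2) join segments that contain linked vertices, and such segments lie in the same component of $G-F$. If $I$ is a dense segment of $C$, more than $q+f$ vertices of $U_C$ are linked to $I$. More than $q$ of them survive, and these lie in the component of $I$. By (H2), this is the same component for all dense segments of $C$. So every edge of $\Gamma$ stays within a component of $G-F$.

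Conversely, take a path in $G-F$ between two vertices of $Q$. Let $u,w$ be consecutive vertices of $Q$ along it. Either they are adjacent, or the vertices between them lie in one component $K$ of $G-Q$. Thus $u$ and $w$ are linked. It suffices to show that their segments are equal or adjacent in $\Gamma$.

Let $u\in U_C$ and $w\in U_{C'}$, where $C$ is at least as deep as $C'$. We claim that $w\in N[C]$. This is clear if $u$ and $w$ are adjacent. Otherwise $u\in N(K)$, so $C$ is an ancestor of $K$. Then $K\subseteq C$, and $w\in N(K)\subseteq N[C]$.

If $w\in N(C)$, rule (R1) joins the two segments. If $w\in C$, then $C'$ is $C$ or a descendant of $C$, so $C'=C$ by the choice of depths. If at least one of the two segments is not dense, (R2) applied to that segment joins them. Otherwise (R3) does. ∎

### 4.3 Answering a query

Given the label of $v\notin F$, the decoder names the component of $v$ as follows.

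- If $v\in Q$, it uses the component of $\Gamma$ containing the segment of $v$.
- Otherwise it finds, in the label of $v$, the maximal unaffected cluster $K\ni v$.
  - If there is a vertex $w\in N(K)\setminus F$, then $w\in Q$ and $v$ is connected to $w$ in $G-F$. The decoder uses the component of $\Gamma$ containing the segment of $w$.
  - If $N(K)\subseteq F$, then $K$ is a component of $G-F$ disjoint from $Q$. The decoder uses the name of $K$.

By Lemma 5, two vertices receive the same name if and only if they are connected in $G-F$.

### 4.4 Proof of Theorem 1

For (c), use the polynomial-time hierarchy and Lemma 4(1). Then $k=O(f\log(2f))$, and (1) gives the stated length.

For (b), use the same hierarchy and Lemma 4(2). There are at most $n^{2f}$ fault sets, each with at most $n$ segments. The vectors $y_I$ do not depend on the sketch. By a union bound, the sketch is correct on all the required vectors with probability at least $1-n^{-3}$.

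For (a), use the hierarchy with $q=f$, and fix a sketch from Lemma 4(2) that is correct on all the required vectors. One exists by the same union bound.

It remains to bound the decoding time. There are $\tilde O(f)$ pairs consisting of an affected cluster $K$ and an ancestor $C$ of $K$. For each pair, the $C$-summary of $\mathbf 1_{N(K)}$ can be computed in $\tilde O(f^2)$ time. For each of the $\tilde O(f)$ segments, evaluating the summary of (2) and running recovery takes $\tilde O(f^2)$ time. So $\Gamma$ and its components are computed in $\tilde O(f^3)$ time. A query needs $O(f+\log n)$ binary searches. ∎

## 5. Constructing the hierarchy

### 5.1 Reduction to one core

**Lemma 6.** Let $C\subseteq V$ be connected and let $W\subseteq V$ be nonempty. There is a set $U\subseteq C$ that satisfies (H2) and (H3) in the role of $U_C$, such that every component $K$ of $C\setminus U$ is contained in a set $A\subseteq V$ with
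$$|A\cap W|\le\tfrac34|W|\qquad\text{and}\qquad |N(K)|\le 6f+|A\cap N(C)|.\tag{3}$$
This holds with $q=f$. With $q=O(f\log(2f))$, the set $U$, its ordering and its guards can be found in deterministic polynomial time.

*Proof of Theorem 3 from Lemma 6.* We build the hierarchy from the top, maintaining (H1). The roots have no neighbors. For a cluster $C$, we obtain its core from Lemma 6 as follows.

- If $|N(C)|\le42f$, take $W=C$. By (3), every child $K$ has $|K|\le\frac34|C|$ and $|N(K)|\le48f$.
- If $42f<|N(C)|\le48f$, take $W=N(C)$. By (3), every child $K$ has $|N(K)|\le6f+36f=42f$.

In both cases no child equals $C$, so the core is nonempty. The second case never occurs twice in a row along a path, so the depth is $O(\log n)$. ∎

### 5.2 Low-degree trees

The next lemma is a form of the argument of Fürer and Raghavachari [FR94].

**Lemma 7.** Given a connected graph $H$ and a nonempty set $U\subseteq V(H)$, one can find in polynomial time either

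- a tree in $H$ of maximum degree at most 4 that contains $U$, or
- a set $X\subseteq V(H)$ such that at least $2|X|+2$ components of $H-X$ meet $U$.

*Proof.* We maintain a forest $T\subseteq H$ that contains $U$, has maximum degree at most 4, and has all its vertices of degree at most 1 in $U$. Initially $T=(U,\emptyset)$. If $T$ is connected, we are done. Otherwise the following procedure either reduces the number of trees of $T$ or finds $X$.

Start with $X$ equal to the set of degree-4 vertices of $T$. Call the components of $T-X$ *pieces*. Each piece $B$ has a *region* $R_B\subseteq V(H)$. The regions are pairwise disjoint, and $R_B\cap V(T)=B$.

For every $v\in R_B$ we keep a *rewiring for $v$*. This is a connected subgraph of $H[R_B]$ containing $B\cup\{v\}$, such that substituting it for $T[B]$ leaves all degrees at most 4 and the degree of $v$ at most 3. Initially $R_B=B$ and every rewiring is $T[B]$. Rewirings in different regions can be applied together.

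Suppose $H-X$ contains a path between two different regions. Take a shortest such path $P$, with ends $a\in R_B$ and $b\in R_{B'}$. Its interior avoids $X$ and all regions, so it avoids $T$. Form $T'$ from $T$ by applying the rewirings for $a$ and $b$ and adding $P$. Then $T'$ has maximum degree at most 4.

If $B$ and $B'$ lie in different trees of $T$, then $T'$ has fewer components than $T$. Take a spanning forest of $T'$ and repeatedly delete leaves outside $U$. This is the improved forest.

Otherwise keep $T$ unchanged. Let $Y\ne\emptyset$ be the set of vertices of $X$ on the $T$-path from $B$ to $B'$, and remove $Y$ from $X$. This merges $Y$ and the pieces adjacent to it in $T$ into one piece. Define its region as the union of $Y$, $V(P)$ and the regions of the merged pieces. The rewiring for a vertex $v$ of the new region is the restriction to that region of one of the following graphs.

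- If $v$ lies in an old region, take $T$ with the old rewiring for $v$ applied.
- If $v$ is an interior vertex of $P$, take $T'$.
- If $v\in Y$, take $T'$ and delete an edge at $v$ of the $T$-path from $B$ to $B'$. This edge lies on a cycle of $T'$ inside the new region, so connectivity is preserved.

Each repetition shrinks $X$. So unless $T$ is improved, we reach a state in which different pieces lie in different components of $H-X$.

In that state, contract every piece of $T$ to a node. The result is a forest with at least two trees, in which the vertices of $X$ have degree 4. A tree with $j$ nodes of degree 4 has at least $2j+1$ nodes of degree at most 1. So at least $2|X|+2$ pieces have at most one edge of $T$ leaving them. Each of these contains a vertex of degree at most 1 in $T$, which belongs to $U$. ∎

### 5.3 Proof of Lemma 6 with $q=f$

Fix $C$ and $W$. Put $\lambda=8f/|W|$, and for $A\subseteq V$ define
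$$\kappa(A)=|N(A)|+\lambda|A\cap W|.$$
Call a set $Z$ *light* if some $A\supseteq Z$ has $\kappa(A)\le6f$, and call such an $A$ a *witness* for $Z$. Otherwise call $Z$ *heavy*. Subsets of light sets are light. Every witness satisfies $|N(A)|\le6f$ and $|A\cap W|\le\frac34|W|$.

Since $|N(A)|=|N[A]|-|A|$, the function $\kappa$ is submodular. So we can test lightness, and find a witness, in polynomial time.

For a fault set $F$, call a component $A$ of $G-F$ *minor* if $|A\cap W|\le|W|/2$, and *major* otherwise. At most one component is major. A minor component has $\kappa(A)\le f+4f$, so it is light. This gives the following fact.

> **(∗)** All heavy connected sets disjoint from a fault set $F$ lie in the same component of $G-F$, namely the major one.

Call $U\subseteq C$ *valid* if every component of $C\setminus U$ is light. Equivalently, $U$ meets every heavy connected subset of $C$.

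**Lemma 8 (exchange).** Let $U$ be valid. Let $S\subseteq L\subseteq C$, and suppose every component of $L\setminus S$ is light. Then
$$U'=(U\setminus L)\cup(N(L)\cap C)\cup S$$
is valid.

*Proof.* A component of $C\setminus U'$ avoids $N(L)$, so it is either contained in $L$ or disjoint from $L$. In the first case it lies in a component of $L\setminus S$. In the second case it avoids $U$, so it lies in a component of $C\setminus U$. Either way it is light. ∎

The local search maintains a valid set $U$ and a family $\mathcal Z$ of pairwise disjoint heavy connected subsets of $C$. Each member of $\mathcal Z$ has one arbitrarily chosen vertex, its *anchor*. Initially $U=C$ and $\mathcal Z=\emptyset$. We apply the following moves as long as any of them is possible.

**Move 1.** For each component $K$ of $C\setminus U$, compute a witness $A$. If one of these satisfies
$$|U\cap N[A]|>|N(A)\cap C|,$$
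exchange with $L=A\cap C$ and $S=\emptyset$. The new set is contained in $(U\setminus N[A])\cup(N(A)\cap C)$, so it is smaller than $U$.

**Move 2.** Suppose that for some fault set $F$, a minor component $A$ of $G-F$ has $|U\cap A|>f$. Exchange with $L=A\cap C$ and $S=\emptyset$. Since $N(L)\cap C\subseteq F$, the new set is smaller than $U$.

**Move 3.** If $|U|\ge2$, let $H$ be $G[C]$ with a clique added on the anchors, and apply Lemma 7 to $H$ and $U$. The move is possible if the lemma returns a set $X$.

At most one component of $H-X$ contains anchors. So at least $2|X|+1$ components meet $U$ and contain no anchor. These contain no added edge, so they are also components of $C\setminus X$ in $G$. One of the following cases holds.

- At least $|X|+1$ of them are light. Exchange with $L$ equal to the union of the light ones and $S=\emptyset$. Since $N(L)\cap C\subseteq X$ and $|U\cap L|>|X|$, the set $U$ shrinks.
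- At least $|X|+1$ of them are heavy. Delete from $\mathcal Z$ the at most $|X|$ members that meet $X$, and add these heavy components. Every retained member lies in the component of $H-X$ that contains the anchors, so the members remain disjoint. The family $\mathcal Z$ grows.

Every move decreases $|U|-|\mathcal Z|$, so the search stops after at most $2n$ moves. We now check the conclusions of Lemma 6.

**Property (3).** Let $K$ be a component of $C\setminus U$, and let $A$ be its computed witness. Then $|A\cap W|\le\frac34|W|$. Also $N(K)\subseteq N[A]\cap(U\cup N(C))$. Since Move 1 is not possible,
$$
\begin{aligned}
|N(K)|&\le |U\cap N[A]|+|N(C)\cap N[A]|\\
&\le |N(A)\cap C|+|N(A)\setminus C|+|A\cap N(C)|\\
&\le 6f+|A\cap N(C)|.
\end{aligned}
$$

**Property (H2).** Since Move 2 is not possible, only the major component can contain more than $f$ vertices of $U$.

**Property (H3).** This is trivial if $|U|\le1$. Otherwise, since Move 3 is not possible, Lemma 7 returned a tree $T\subseteq H$ of maximum degree at most 4 containing $U$.

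For each edge $e$ of $T$ define a set $\sigma(e)\subseteq C$. If $e$ is an edge of $G$, let $\sigma(e)$ consist of its two ends. Otherwise $e$ joins the anchors of two sets $Z,Z'\in\mathcal Z$, and we let $\sigma(e)=Z\cup Z'$.

If a fault set $F$ avoids $\sigma(e)$, then the ends of $e$ are connected in $G-F$. For an added edge this follows from (∗). A vertex $v$ lies in $\sigma(e)$ only if $e$ is incident to $v$, or to the anchor of the member of $\mathcal Z$ containing $v$. So $v$ lies in $\sigma(e)$ for at most 8 edges $e$.

Take a closed walk that traverses every edge of $T$ exactly twice, and order $U$ by first visit. Let $P_i$ be the union of the sets $\sigma(e)$ over the edges traversed between the first visits to $u_i$ and $u_{i+1}$. Then $u_i,u_{i+1}\in P_i$, and every vertex lies in at most 16 guards. If $F$ avoids $P_i$, consecutive vertices on this part of the walk are connected in $G-F$, and hence so are $u_i$ and $u_{i+1}$.

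This proves Lemma 6 with $q=f$, and completes the proof of Theorem 1(a).

### 5.4 Polynomial time

Only Move 2 is not polynomial. We replace it by a move guided by a fractional hitting set.

For $x\in\mathbb R_{\ge0}^C$, the *$x$-length* of a path is the sum of $x$ over its vertices, including both ends. Let $d_x(u,v)$ be the least $x$-length of a path from $u$ to $v$ in $G[C]$. Call $x$ *feasible* if for every $u\in C$ there are vectors $a,b\in\mathbb R_{\ge0}^V$, depending on $u$, such that
$$
\begin{aligned}
&a_v\ge1-d_x(u,v) &&\text{for all } v\in C,\\
&a_v\le a_w+b_w &&\text{for all ordered pairs of adjacent } v,w\in V,\\
&b(V)+\lambda\,a(W)\le5f.
\end{aligned}\tag{4}
$$
The all-ones vector is feasible, with $a=b=0$.

Minimizing $x(C)$ over feasible $x$ is a linear program of polynomial size. To see this, replace $d_x(u,v)$ by a variable $\delta_{uv}$, subject to $\delta_{uu}\le x_u$ and $\delta_{uw}\le\delta_{uv}+x_w$ for adjacent $v,w\in C$. These constraints force $\delta\le d_x$ and allow equality. Fix an optimal solution $x$.

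**Lemma 9.** If $F$ is a fault set and $A$ is a minor component of $G-F$, then $x(A\cap C)\le f$.

*Proof.* Let $x'$ equal $0$ on $A\cap C$, equal $1$ on $F\cap C$, and agree with $x$ elsewhere. We show that $x'$ is feasible.

For $u\in A\cap C$, take $a=\mathbf 1_A$ and $b=\mathbf 1_F$. Every path leaving $A$ meets $F$, which gives the first two conditions in (4). The third holds because $A$ is minor.

For $u\in C\setminus A$, keep the vectors $a,b$ used for $x$. A path from $u$ of $x'$-length less than 1 avoids $F$. It therefore avoids $A$, and its $x$-length equals its $x'$-length. So the first condition in (4) still holds, and the others are unchanged.

By optimality, $x(C)\le x'(C)\le x(C)-x(A\cap C)+f$. ∎

**Lemma 10.** For every $u\in C$, the ball $\{v\in C: d_x(u,v)\le1/6\}$ is light.

*Proof.* Take $a,b$ from (4). Choose $\theta$ uniformly from $(0,5/6)$ and let $A_\theta=\{v:a_v>\theta\}$. This set always contains the ball.

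A vertex $w$ lies in $A_\theta$ with probability at most $\frac65a_w$. It lies in $N(A_\theta)$ only if $a_w\le\theta<a_w+b_w$, which has probability at most $\frac65b_w$. So the expectation of $\kappa(A_\theta)$ is at most $\frac65\cdot5f=6f$, and some $A_\theta$ is a witness. ∎

Let $\gamma=\lceil18\ln(18f)\rceil$, and note that $\gamma\ge18$.

**Lemma 11.** Given $L\subseteq C$, one can find in polynomial time a set $S\subseteq L$ with $|S|\le\gamma\,x(L)$ such that every component of $L\setminus S$ is light.

*Proof.* We maintain a set $J$ of unprocessed vertices, initially $L$. Each step finds disjoint sets $Z,Y\subseteq J$, not both empty, such that
$$Z\text{ is light},\qquad N(Z)\cap J\subseteq Y,\qquad |Y|\le\gamma\,x(Z\cup Y).$$
It adds $Y$ to $S$ and removes $Z\cup Y$ from $J$. When $J$ is empty, we have $|S|\le\gamma\,x(L)$, and every component of $L\setminus S$ lies in one of the sets $Z$. It remains to describe a step.

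If some $v\in J$ has $x_v\ge1/18$, take $Z=\emptyset$ and $Y=\{v\}$.

Otherwise pick $u\in J$. Let $\rho(v)\ge d_x(u,v)$ be the least $x$-length of a path from $u$ to $v$ in $G[J]$, or $\infty$ if there is none. Define
$$Z_r=\{v\in J:\rho(v)\le r\},\qquad Y_r=\{v\in J:\rho(v)-x_v\le r<\rho(v)\}.$$
By Lemma 10, $Z_{1/6}$ is light.

If $x(Z_{1/6})\ge f$, compute a witness $A$ for $Z_{1/6}$, and take $Z=A\cap J$ and $Y=N(A)\cap J$. Then $|Y|\le6f\le6\,x(Z)$, as required.

Now suppose $x(Z_{1/6})<f$. For every $r\in[0,1/9]$ we have $u\in Z_r\cup Y_r\subseteq Z_{1/6}$ and $N(Z_r)\cap J\subseteq Y_r$. It suffices to find such an $r$ with $|Y_r|\le\gamma\,x(Z_r\cup Y_r)$. There are only $O(n)$ distinct pairs $(Z_r,Y_r)$ to try.

Suppose none works, and put $\Phi(r)=\int_0^r|Y_\tau|\,d\tau$. A vertex $v$ contributes at most $x_v$ to $\Phi(r)$, and it contributes only if $v\in Z_r\cup Y_r$. So on $[0,1/9]$,
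$$\Phi(r)\le x(Z_r\cup Y_r)<f\qquad\text{and}\qquad |Y_r|>\gamma\,\Phi(r).$$
In particular $|Y_r|\ge1$, so $\Phi(1/18)\ge1/18$. The function $\Phi$ is continuous and piecewise linear, with $\Phi'\ge\gamma\Phi$ wherever the derivative exists. Hence $\Phi(1/9)\ge e^{\gamma/18}/18\ge f$, a contradiction. ∎

We replace Move 2 by the following.

**Move 2′.** Minimize the submodular function
$$g(L)=|N(L)\cap C|+\gamma\,x(L)-|U\cap L|$$
over $L\subseteq C$. If the minimum is negative, take a minimizer $L$, compute $S$ by Lemma 11, and exchange. The new set has size at most $|U|+g(L)<|U|$.

The search still makes at most $2n$ moves, and each now takes polynomial time. The proofs of (3) and (H3) are unchanged.

For (H2), let $A$ be a minor component of $G-F$ and let $L=A\cap C$. When the search stops, $g(L)\ge0$. Since $N(L)\cap C\subseteq F$, Lemma 9 gives
$$|U\cap A|\le|N(L)\cap C|+\gamma\,x(L)\le(1+\gamma)f.$$
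So (H2) holds with $q=(1+\gamma)f=O(f\log(2f))$. This completes the proofs of Lemma 6, Theorem 3 and Theorem 1. ∎

## 6. The lower bound

The following is a small variation on the counting arguments in [DP20, PPP24].

**Proposition 12.** For $1\le f\le n/4$, every labeling scheme that answers all queries correctly needs labels of $\Omega(f\log(n/f))$ bits.

*Proof.* Take a clique $B$ on $\lceil n/2\rceil$ vertices. Join each remaining vertex $v$ to an arbitrary $f$-subset of $B$. For an $f$-subset $F\subseteq B$ and $t\in B\setminus F$, the vertex $v$ is disconnected from $t$ in $G-F$ exactly when $F$ is the neighborhood of $v$. So the $n$ labels determine the graph. If each label has at most $\ell$ bits, then
$$2^{(\ell+1)n}\ge\binom{\lceil n/2\rceil}{f}^{\lfloor n/2\rfloor}\ge\Big(\frac n{2f}\Big)^{f\lfloor n/2\rfloor}.$$
Taking logarithms proves the claim. ∎

## 7. Predicted failures

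*Proof of Theorem 2.* We build one structure for every power of two $f\le4d$. The decoder uses the smallest $f\ge\max\{1,\eta\}$.

Fix $f$, and construct the labels of Theorem 1(c) for $G'=G-\widehat D$. Write $N_G$ for neighborhoods in $G$. For every $u\in V$, define $M_u\in\mathbb Z^V$ as in Section 4.1, using the clusters of $G'$ but with $N_G$ in place of $N$. Entries $M_u(w)$ with $u,w\notin\widehat D$ are unchanged. We store the following additional data:

- with each cluster $C$ recorded in a label, the bit vector of $N_G(C)\cap\widehat D$;
- with each stored summary, the entries on $\widehat D$ of the vector it summarizes;
- in the label of each $r\in\widehat D$, its index in $\widehat D$ and the entries of $M_r$ on $\widehat D$.

Over all values of $f$, each label has $\tilde O(d)$ bits.

Given $D$, let $F=D\setminus\widehat D$ and $R=\widehat D\setminus D$. Both have at most $f$ vertices, and $G-D$ is obtained from $G'-F$ by restoring $R$. The decoder builds $\Gamma$ for $G'$ and $F$, and adds a segment $\{r\}$ for each $r\in R$.

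Define links and the vectors $y_I$ as before, using $N_G$. For every segment $I$, old or new, and every $r\in R$, the decoder computes the entry $y_I(r)$ by (2). It joins $I$ to $\{r\}$ if this entry is positive. There are $\tilde O(f^2)$ such entries, and each takes $\tilde O(f)$ time.

The new edges come from links between surviving vertices, so they stay within components of $G-D$. Conversely, on a path in $G-D$, consecutive vertices of $Q\cup R$ are linked. A link with an end in $R$ is represented by a new edge, and the remaining cases are covered by the proof of Lemma 5. So $\Gamma$ represents connectivity in $G-D$ among the vertices of $(Q\setminus F)\cup R$.

Queries proceed as in Section 4.3, with $Q\cup R$ in place of $Q$. For a maximal unaffected cluster $K$, we look for a surviving neighbor among its $O(f)$ neighbors in $G'$ and among the vertices of $R$. This takes $\tilde O(f)$ time. ∎

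To see that $\Omega(dn)$ bits are necessary for $d\le n/2$, take $|\widehat D|=d$ and an arbitrary bipartite graph between $\widehat D$ and $V\setminus\widehat D$. When $D=\widehat D\setminus\{r\}$, a vertex $v\notin\widehat D$ is connected to $r$ exactly when it is adjacent to $r$. So any oracle that is always correct determines all $d(n-d)$ adjacencies.

## 8. Remaining questions

For $f\le n^{1-\varepsilon}$, the optimal length of labels that answer all queries correctly lies between $\Omega(f\log n)$ and $O(f\log^2 n)$. We do not know where in this range it lies. We also leave open whether labels of length $\tilde O(f)$ can be decoded in $\tilde O(f^2)$ time, which would match the update time of the best centralized oracles.

## References

- [ALLS26] A. Anand, E. Lee, Y. Long, T. Saranurak. Local important separators with applications to unbreakable decomposition and multicut. arXiv:2610.39030, 2026.
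- [CLPPS19] M. Cygan, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, S. Saurabh. Minimum bisection is fixed-parameter tractable. *SIAM J. Comput.*, 2019.
- [CM05] G. Cormode, S. Muthukrishnan. An improved data stream summary: the count-min sketch and its applications. *J. Algorithms*, 2005.
- [CT07] B. Courcelle, A. Twigg. Compact forbidden-set routing. STACS 2007.
- [DP20] R. Duan, S. Pettie. Connectivity oracles for graphs subject to vertex failures. *SIAM J. Comput.*, 2020. arXiv:1607.06865.
- [FR94] M. Fürer, B. Raghavachari. Approximating the minimum-degree Steiner tree to within one of optimal. *J. Algorithms*, 1994.
- [GLS81] M. Grötschel, L. Lovász, A. Schrijver. The ellipsoid method and its consequences in combinatorial optimization. *Combinatorica*, 1981.
- [GVY96] N. Garg, V. Vazirani, M. Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. *SIAM J. Comput.*, 1996.
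- [HKP23] B. Hu, E. Kosinas, A. Polak. Connectivity oracles for predictable vertex failures. arXiv:2312.08489, 2023.
- [LLPSW26] X. Li, Y. Long, D. Pidugu, T. Saranurak, B. Wang. Connectivity oracle under vertex failures by shortcutting unbreakable decomposition. arXiv:2605.07168, 2026.
- [Lon26] Y. Long. Vertex-failure distance oracles and labeling schemes: compact and constant-approximate. arXiv:2610.02016, 2026.
- [LPS25] Y. Long, S. Pettie, T. Saranurak. Connectivity labeling schemes for edge and vertex faults via expander hierarchies. SODA 2025. arXiv:2410.18885.
- [LPS26] Y. Long, S. Pettie, T. Saranurak. Deterministic edge-fault-tolerant connectivity labeling schemes with nearly optimal label size. arXiv:2609.09031, 2026.
- [LS22] Y. Long, T. Saranurak. Near-optimal deterministic vertex-failure connectivity oracles. FOCS 2022. arXiv:2205.03930.
- [LW24] Y. Long, Y. Wang. Better decremental and fully dynamic sensitivity oracles for subgraph connectivity. arXiv:2402.09150, 2024.
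- [PP22] M. Parter, A. Petruschka. Õptimal dual vertex failure connectivity labels. DISC 2022. arXiv:2208.10168.
- [PPP24] M. Parter, A. Petruschka, S. Pettie. Connectivity labeling and routing with multiple vertex failures. STOC 2024. arXiv:2307.06276.
- [Ree97] B. Reed. Tree width and tangles: a new connectivity measure and some applications. *Surveys in Combinatorics*, 1997.
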